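# Worst-Case Optimal Polynomial Intersection over Every Finite Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** An instance of *Optimal Polynomial Intersection* (OPI) attaches a list $S_i\subseteq\mathbb F_q$ to each of $m$ evaluation points. The goal is a polynomial of degree less than $n$ whose values land in many of the lists. Sun and Wootters asked how many lists can be hit in the worst case. They beat the semicircle law of Decoded Quantum Interferometry at high rates over prime fields, and later improvements also need a prime field or growing characteristic.

We answer the question over every finite field. At every positive rate and list density, some polynomial hits a $1-o(1)$ fraction of the lists. In characteristic $p$, some polynomial hits *all* of them once the density exceeds $1/p$ by a constant. The threshold $1/p$ is optimal.

These statements fail for general MDS codes, for which we prove a Cauchy–Davenport theorem instead. Over prime fields it gives perfect solutions for lists of density $\rho$ at all rates above $1-\rho$. For balanced lists, this lowers the best previous threshold from $0.7158$ to $1/2$.

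## 1 Introduction

Throughout, $\mathbb F=\mathbb F_q$ has characteristic $p$.

**Problem 1.1 (OPI).** Let $1\le n\le m\le q$, and let $a_1,\dots,a_m\in\mathbb F$ be distinct. Given $S_1,\dots,S_m\subseteq\mathbb F$, maximize
$$s(Q):=\tfrac1m\,|\{i:Q(a_i)\in S_i\}|$$
over $Q\in\mathbb F[X]$ with $\deg Q<n$.

For rate $R=n/m$ and lists of density $\rho$, Decoded Quantum Interferometry (DQI) [JSW+25] attains $\mathrm{SCL}_\rho(R/2)-o(1)$. Here the *semicircle law* is
$$\mathrm{SCL}_\rho(\mu)=\big(\sqrt{\mu(1-\rho)}+\sqrt{\rho(1-\mu)}\big)^2$$
for $\mu\le1-\rho$, and $1$ for larger $\mu$. Sun and Wootters [SW26a] asked how far this is from the truth.

**Question 1.2** ([SW26a]). For fixed $R$ and $\rho$ and $m\to\infty$, how small can $\max_Q s(Q)$ be over $\mathbb F_q$? When must a perfect solution exist?

Over prime fields with $\rho\sim1/2$, they beat the semicircle law for $0.6225\le R<1$ and obtained $s=1-o(1)$ for $R\ge0.7496$. Their proof draws on the leakage resilience of Shamir's scheme, which fails over extension fields [GW17], and they left extension fields open. Their bounds hold for the following more general problem.

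**Problem 1.3 (MDS Max-LINSAT).** Let $B\in\mathbb F^{m\times n}$ generate an MDS code, so any $n$ of its rows are independent. Maximize $s(x):=\frac1m|\{i:(Bx)_i\in S_i\}|$ over $x\in\mathbb F^n$.

**Our contributions.**

- We determine the asymptotic worst-case value of OPI over every finite field, and the density threshold for perfect solutions.
- We improve the known bounds for arbitrary MDS codes, and show that these codes can behave differently from Reed–Solomon codes.
- As a tool, we prove a subexponential list-recovery bound for Reed–Solomon codes of any rate below one, in every characteristic.

### 1.1 Main Results

**Theorem 1.4 (OPI over every field).** For all $R,\rho,\varepsilon>0$ there is $m_0$ such that the following holds for every OPI instance with $m\ge m_0$ and $n\ge Rm$, over any finite field.

1. If $|S_i|\ge\rho q$ for all $i$, then some $Q$ has $s(Q)\ge1-\varepsilon$.
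2. If $|S_i|\ge(1/p+\varepsilon)q$ for all $i$, then some $Q$ has $s(Q)=1$.

**Remark 1.5.** The constant $1/p$ cannot be lowered at any rate below one [HY26]. Take a nonzero dual codeword $y$. On its support let $S_i=\{x:\operatorname{Tr}(y_ix)=z_i\}$, where the $z_i\in\mathbb F_p$ have nonzero sum. These lists have density $1/p$, and no codeword meets them all.

Part 1 follows from a counting statement.

**Theorem 1.6 (Weighted count).** For all $R>0$ and $M\ge1$ there is $c>0$ such that the following holds for all large $m$, uniformly in the field and the evaluation points. If $n\ge Rm$ and $w_i:\mathbb F\to[1/M,M]$, then
$$\mathbb E_{\deg Q<n}\prod_{i=1}^m w_i(Q(a_i))=(1\pm e^{-cm})\prod_{i=1}^m\mathbb E\,w_i.$$

For general MDS codes we have a non-asymptotic bound.

**Theorem 1.7 (All MDS codes).** In Problem 1.3, let the $S_i$ be nonempty and put $r_i=\lceil p|S_i|/q\rceil$. Then some $x$ satisfies at least
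$$\min\Big\{m,\ n+\Big\lfloor\frac1p\sum_{i=1}^m(r_i-1)\Big\rfloor\Big\}$$
constraints.

Over a prime field $r_i=|S_i|$. Moreover, MDS codes of fixed rate in $(0,1)$ have $p\to\infty$ [SW26a, Lemma 2.1]. This gives the following.

**Corollary 1.8.** Over prime fields, MDS Max-LINSAT with rate $R$ and density $\rho$ has a solution with $s(x)\ge\min\{1,R+\rho\}-o(1)$. It has a perfect solution if $R>1-\rho$ and $m$ is large.

In the notation of [SW26a], the saturation threshold therefore satisfies $2\mu_1(\rho)\le1-\rho$. In characteristic $p$, Theorem 1.7 gives perfect solutions for lists of size $q/p+1$ at rate $1-1/p$. These two parameters cannot both be lowered.

**Proposition 1.9.** For every prime $p$ and $0<R<1-1/p$ there is $\delta>0$ with the following property. For all large $m$, some MDS Max-LINSAT instance in characteristic $p$, with $n=\lceil Rm\rceil$ and $|S_i|=q/p$, has $\max_xs(x)\le1-\delta$.

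### 1.2 Technical Overview

Write $\mathsf T(w)=\mathbb E_Q\prod_iw_i(Q(a_i))$, where each $w_i$ has mean one. By $n$-wise independence, the polynomial $z\mapsto\mathsf T(1-z+zw)-1$ vanishes to order greater than $n$ at zero. If it is at most $e^{o(m)}$ on a complex neighborhood of $[0,1]$, the Schwarz lemma makes it exponentially small at $z=1$. So we need only subexponential upper bounds, but we need them for complex weights.

**Sparse weights.** If each weight has boundedly many Fourier coefficients, the bound follows from list recovery of the dual code. Section 3 proves this list-recovery bound.

**Nonnegative weights.** We remove a block of coordinates by taking a high moment. The correlation functions that appear are almost Fourier-sparse, whatever the original weights were. Induction on the number of blocks finishes this case.

**Complex weights.** Consider a quadratic phase $g$ in characteristic two. It factors as
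$$g(v_0+v_1)=g(v_0)\,g(v_1)\,\psi(\xi(v_1)v_0),$$
where $\psi$ is an additive character. Across $m$ coordinates, the factors $g_i(v_0)$ take only $2^m$ joint values. After taking an $r$th moment, fixing them costs $2^{m/r}$, and what remains is a character in $v_0$. Section 4 carries this out for arbitrary functions, one Gowers norm at a time. It uses no inverse theorem for these norms.

**General MDS codes.** Theorem 1.7 has a separate, short proof. An instance with no good solution puts a product of linear forms inside an ideal generated by $p$th powers. We differentiate a minimal such product.

### 1.3 Related Work

**OPI.** Horinaga and Yamakawa [HY26] obtained perfect solutions for balanced lists at $R>0.7158$, for all MDS codes in growing characteristic. They and Jo [Jo26] also gave quantum algorithms. For Reed–Solomon codes over prime fields, Sun and Wootters [SW26b] obtained perfect solutions when $R>1/2$, when $R+\rho>1$, and slightly below rate $1/2$ for balanced lists. They reached every rate for random evaluation points over large prime fields.

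**Leakage resilience.** The closest work is by Zhang, Wang and Kong [ZWK26], who prove leakage resilience of Shamir's scheme at every positive rate over prime fields. We regard the prime-field case of Theorem 1.4 as within reach of their method; our contribution there is that the field is arbitrary. They approximate by phases of univariate polynomials of bounded degree. Over extension fields, phases such as $\psi(\lambda x^{1+\sqrt q})$ matter as well. Lemma 4.3 treats error terms as they do.

**Techniques.** The interpolation in Lemma 3.3 is the method of the recent capacity results for Reed–Solomon codes [B+26, Jer26]. The $\sigma$-algebras of Section 4 come from the work of Host and Kra [HK05] and Szegedy [Sze12]. Paying for a dense set with a high moment is familiar from Kelley and Meka [KM23].

Differentiating inside a Frobenius power is a standard device for $F$-pure thresholds; see [BS15]. A different Cauchy–Davenport theorem for linear maps appears in [HKK18]. For interval lists, Theorem 1.7 is related to the covering radius of lattice zonotopes [HM17, ABD26].

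### 1.4 Discussion and Open Problems

Our results are existential, and our proof gives no explicit $m_0$. For $q=O(m)$ and balanced lists, a first-moment bound shows that $n=\Omega(m/\log m)$ is needed in Theorem 1.4. Is this order sufficient?

We also do not determine the saturation threshold of general MDS codes over prime fields. In particular, we do not know whether $2\mu_1(1/2)<1/2$.

## 2 Preliminaries

### 2.1 Coding Theory

For $I\subseteq[m]$, distinct $a_i$ and nonzero $\lambda_i$, the *GRS code with parameter $n$* is
$$C=\{(\lambda_iQ(a_i))_{i\in I}:\deg Q<n\}.$$
Any $n$ or fewer coordinates of a uniform codeword are independent and uniform. The dual is a GRS code with parameter $|I|-n$, or is zero if $n\ge|I|$.

Deleting coordinates preserves the parameter. For $|A|<n$, let $C_A$ be the subcode vanishing on $A$. On $I\setminus A$ it is a GRS code with parameter $n-|A|$.

Hasse derivatives are defined by $P(X+Z)=\sum_jP^{[j]}(X)Z^j$.

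### 2.2 Gowers Norms

Fix a nontrivial additive character $\psi$ of $\mathbb F$. Fourier coefficients are normalized as averages. Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and
$$\|f\|_{U^s}^{2^s}=\mathbb E_{x,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x).$$
Recall that $\|f\|_{U^2}^4=\sum_\xi|\hat f(\xi)|^4$. A function *ignores* a variable if it does not depend on it. We use the Gowers–Cauchy–Schwarz inequality in the following form, which results from one application of Cauchy–Schwarz for each $h^j$.

**Fact 2.1.** Let $h^1,\dots,h^s\in(\mathbb F^D)^I$ be independent random vectors, each uniform when restricted to $J\subseteq I$. Let $\phi_j$ be a function of these vectors that ignores $h^j$, with $|\phi_j|\le1$. Then
$$\Big|\mathbb E\ \phi_1\cdots\phi_s\prod_{i\in J}g_i(h^1_i+\dots+h^s_i)\Big|\le\prod_{i\in J}\|g_i\|_{U^s}.$$

### 2.3 Limits and Conventions

Sections 4 and 5.1 work along a sequence of instances with $m\to\infty$, in which the field may vary. There, limits and $o(\cdot)$ are taken along a fixed nonprincipal ultrafilter. A bound valid for every sequence of choices is automatically uniform, because we may make the worst choice in each term.

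Let $\Omega_D=[m]\times\mathbb F^D$, with points $(i,v_0,\dots,v_{D-1})$, and write $F_i=F(i,\cdot)$. We also write $\Omega_D$ for the ultraproduct of these spaces with its Loeb probability measure; see [ES12]. The algebra $L^\infty(\Omega_D)$ consists of the uniformly bounded sequences of functions, modulo those whose $L^2$ norm tends to zero. Integrals are limits of averages. We call such a sequence a *representative*, and we include all null sets in every $\sigma$-algebra.

We write $\mathbb E[F\mid i]$ for the function $i\mapsto\mathbb EF_i$, and set $\|F\|_{U^s}^{2^s}=\lim\mathbb E_i\|F_i\|_{U^s}^{2^s}$. A *bounded limit* is an $L^2$ limit of uniformly bounded elements of $L^\infty(\Omega_D)$.

**Fact 2.2.**

1. Let $H\le\mathbb F^D$, and let $\mathrm{Av}_H$ average over translations by $H$. Then $\mathrm{Av}_H$ fixes every function that is invariant under each such translation. If $\mathcal B$ is a translation-invariant $\sigma$-algebra, then $\mathrm{Av}_H$ preserves $L^2(\mathcal B)$ and commutes with $\mathbb E[\,\cdot\mid\mathcal B]$.
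2. Let $\mathfrak A\subseteq L^\infty(\Omega_D)$ be a unital algebra closed under conjugation. Its $L^2$ closure is $L^2(\sigma(\mathfrak A))$, and every bounded function in this closure is a bounded limit of elements of $\mathfrak A$.

*Proof.* By random sampling, $\mathrm{Av}_HF$ is within $\|F\|_2/\sqrt N$ of an average of $N$ translates of $F$. Since $\mathrm{Av}_H$ is an orthogonal projection, this gives (1). Item (2) is the standard consequence of the Weierstrass theorem, applied to truncations of real and imaginary parts. ∎

## 3 List Recovery in Every Characteristic

Fix $\theta\in(0,1)$ and an integer $K\ge1$. Let $a_1,\dots,a_m\in\mathbb F$ be distinct, and let $\Xi_i\subseteq\mathbb F$ have size at most $K$. Put $k=\lfloor(1-\theta)m\rfloor$ and
$$\mathcal L=\{P\in\mathbb F[X]:\deg P\le k,\ P(a_i)\in\Xi_i\text{ for all }i\}.$$

**Theorem 3.1.** We have $|\mathcal L|\le e^{o(m)}$, uniformly in the field, the points and the lists.

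This is the combination of the next two lemmas.

### 3.1 Fixed Characteristic

**Lemma 3.2.** For each fixed $p$, we have $|\mathcal L|\le e^{o(m)}$.

*Proof.* Implied constants may depend on $p,K,\theta$. Let $Y_j=(P^{[j]})_{P\in\mathcal L}\in\mathbb F(X)^{\mathcal L}$, and take powers of vectors coordinatewise. Define
$$V_e=\operatorname{span}_{\mathbb F(X)}\{Y_j^{p^t}:0\le t\le e,\ 0\le j<p^{e-t}\},\qquad r_e=\dim V_e.$$
Scale the Plücker coordinates of $V_e$ to be coprime polynomials, and let $h_e\ge0$ be their largest degree. We claim that
$$h_e\le p\,h_{e-1}-(m-k)(r_e-r_{e-1})\qquad(e\ge K).\tag{3.1}$$

Let $U\subseteq V_e$ be spanned by the generators with $t\ge1$. These are the $p$th powers of the generators of $V_{e-1}$. Hence $\dim U=r_{e-1}$, and $U$ has a polynomial Plücker vector $\omega$ of degree $ph_{e-1}$.

Let $j_1<\dots<j_\ell$ be the indices $j<p^e$ for which $Y_j\notin U+\operatorname{span}(Y_0,\dots,Y_{j-1})$. Then $\ell=r_e-r_{e-1}$, and
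$$\omega\wedge Y_{j_1}\wedge\dots\wedge Y_{j_\ell}\tag{3.2}$$
is a Plücker vector of $V_e$ of degree at most $ph_{e-1}+k\ell$. To prove (3.1), it suffices to show that (3.2) is divisible by $(X-a_i)^\ell$ for every $i$.

Put $Z=a_i-X$ and $y=(P(a_i))_{P\in\mathcal L}$, so that $y=\sum_jZ^jY_j$. The vanishing polynomial of the $\mathbb F_p$-span of $\Xi_i$ is additive and has a nonzero linear coefficient. Therefore $y=\sum_{t=1}^K\lambda_ty^{p^t}$ for some $\lambda_t\in\mathbb F$. It follows that
$$u:=\sum_{t=1}^K\lambda_t\Big(\sum_{j<p^{e-t}}Z^jY_j\Big)^{p^t}$$
lies in $U$ and satisfies $u\equiv y\pmod{Z^{p^e}}$. So for $j<p^e$, the vector
$$Y_j':=Z^{-j}\Big(\sum_{j'\le j}Z^{j'}Y_{j'}-u\Big)$$
has polynomial entries divisible by $Z$. It differs from $Y_j$ by an element of $U+\operatorname{span}(Y_0,\dots,Y_{j-1})$. Replacing each $Y_j$ by $Y'_j$ therefore leaves (3.2) unchanged, which proves (3.1).

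Now $h_{K-1}=O(m)$ and $r_{K-1}=O(1)$. Dividing (3.1) by $p^e$ and summing gives $\sum_{e\ge K}(r_e-r_{e-1})p^{-e}=O(1)$, and hence $\sum_er_ep^{-e}=O(1)$. For every $E$, some $e\le E$ thus has $r_e=O(p^e/E)$.

At any point $x$, the matrix $(P^{[j]}(x))_{P\in\mathcal L,\,j<p^e}$ has rank at most $r_e$. A polynomial of degree less than $m$ is determined by these derivatives at $\lceil m/p^e\rceil$ points. So the $\mathbb F$-span of $\mathcal L$ has dimension $O(m/E+p^E)$.

An element of this span is determined by its values at that many suitably chosen $a_i$. Hence $\log|\mathcal L|=O(m/E+p^E)$. Let $m\to\infty$, and then $E\to\infty$. ∎

### 3.2 Large Characteristic

Let $N(w)$ count the partitions of integers at most $w$. We use two classical facts. The Hardy–Ramanujan formula [HR18] gives $N(w)\asymp w^{-1/2}e^{\pi\sqrt{2w/3}}$. By Erdős and Lehner [EL41], almost all partitions of $w$ have $(1+o(1))\frac{\sqrt{6w}}{2\pi}\log w$ parts.

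**Lemma 3.3.** For every $\varepsilon>0$, we have $|\mathcal L|\le e^{\varepsilon m}$ once $p$ and $m$ are large in terms of $\varepsilon,K,\theta$.

*Proof.* **Interpolation.** Take a large constant $W$, and put
$$u=\sqrt{6W}/\pi,\qquad\kappa=u\log u,\qquad D=\lfloor(1+\theta/2)\kappa\rfloor,\qquad\nu=\lceil(1-\theta/4)\kappa\rceil.$$
Give the indeterminate $Y_j$ weight $j$. We seek $\mathcal R\in\mathbb F[X,Y_0,\dots,Y_W]$ of weight at most $W$, total $Y$-degree at most $D$, and $X$-degree less than $\theta\kappa m/4$.

Monomials in $Y_1,Y_2,\dots$ correspond to partitions. At least $N(W)/2$ of them have weight at most $W$ and degree at most $(1+\theta/4)\kappa$. Multiplying these by powers of $Y_0$ and $X$, we get at least $\theta^2\kappa^2mN(W)/32$ unknown coefficients.

For each $i$ and $y\in\Xi_i$, substitute $X=a_i+Z$, and let $Y_j$ be the $j$th Hasse derivative of $y+\sum_{t\ge1}z_tZ^t$. If $z_t$ has weight $t$, the coefficient of $Z^e$ in the result is a polynomial in the $z_t$ of weight at most $W+e$. Require it to vanish identically for all $e<\nu$. The number of linear conditions is at most
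$$Km\nu N(W+\nu)=O\big(Km\kappa\,e^{\nu/u}N(W)\big)=O\big(Km\kappa\,u^{1-\theta/4}N(W)\big).$$
For large $W$ this is less than the number of unknowns, so a nonzero $\mathcal R$ exists.

For $P\in\mathcal L$, the polynomial $\mathcal R(X,P,\dots,P^{[W]})$ vanishes to order at least $\nu$ at every $a_i$. Its degree is less than $\theta\kappa m/4+kD\le\nu m$, so it is zero.

**Counting.** Fix $J>W$ and assume $p>\max(J,D)$. Repeatedly differentiate $\mathcal R$ with respect to the last $Y$-variable that occurs. Within $D$ steps we reach a nonzero element of $\mathbb F[X]$. So $\mathcal L$ is covered by at most $D$ classes $\mathcal L'$ of the following kind. For some $\mathcal R'(X,Y_0,\dots,Y_j)$ of $Y$-degree at most $D$, every $P\in\mathcal L'$ satisfies $\mathcal R'=0$ and $\mathcal S:=\partial\mathcal R'/\partial Y_j\ne0$.

Differentiating $\mathcal R'=0$ in $X$ expresses $\mathcal SP^{[j+1]}$ as a polynomial of degree at most $D$ in $P,\dots,P^{[j]}$, with coefficients in $\mathbb F[X]$ independent of $P$. By induction, $\mathcal S^{2t}P^{[j+t]}$ is such a polynomial of degree at most $2tD+1$, as long as $j+t<p$. Hence $\mathcal S^{2J}P^{[t]}$ is such a polynomial of degree at most $3JD$ for every $t<J$.

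Choose $\ell=\lceil m/J\rceil$ distinct points of $\overline{\mathbb F}$ at which $\mathcal S$ is nonzero for every $P\in\mathcal L'$. At each such point $x$, consider the polynomials of degree at most $e$ in $(P^{[t]}(x))_{t<J}$, as functions on $\mathcal L'$. Multiplying by $\mathcal S^{2Je}$ shows that they span a space of dimension at most $(3JDe+1)^{W+1}$.

Every function on $\mathcal L'$ is a polynomial of degree at most $Km$ in the values $P(a_i)$. By Hermite interpolation, these values are linear in the derivatives at our $\ell$ points. Therefore
$$|\mathcal L'|\le\sum_{e_1+\dots+e_\ell\le Km}\ \prod_{t=1}^\ell(3JDe_t+1)^{W+1}\le\binom{Km+\ell}{\ell}(3J^2DK+1)^{(W+1)\ell}.$$
The right side is $\exp(O_{K,\theta}(\ell\log J))$. Taking $J$ large finishes the proof. ∎

## 4 Beyond Linear Phases

### 4.1 Tame Functions

An *ensemble* consists of a sequence of GRS codes $C$ on sets $I\subseteq[m]$, with parameters $n\le m$, and a random $c=(c^0,\dots,c^{D-1})$. The $c^j$ are independent, and each is uniform on a coset of $C$. We require the *rate* $\lim n/m$ to be positive. For a bounded sequence $F$ of functions on $\Omega_D$, put
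$$\mathsf T(F)=\mathbb E_c\prod_{i\in I}F_i(c_i).$$

**Definition 4.1.** For $s\ge2$, call $F$ *$s$-tame* if $|\mathsf T(F)|\le e^{o(m)}$ for every ensemble of rate greater than $1/s$. Call $F$ *tame* if it is $s$-tame for all $s$.

**Lemma 4.2.** If every $F_i$ has at most $K$ nonzero Fourier coefficients, with $K$ fixed, then
$$|\mathsf T(F)|\le e^{o(m)}\prod_{i\in I}\|\hat F_i\|_\infty.$$

*Proof.* Expand each $F_i$. A frequency $(y^0,\dots,y^{D-1})$ contributes only if every $y^j$ lies in $C^\perp$. By Theorem 3.1, at most $e^{o(m)}$ frequencies do. ∎

**Lemma 4.3.** Let $F$ be a bounded sequence, and fix $M$. Suppose that $\|F-F'\|_{U^s}$ can be made arbitrarily small with $F'$ $s$-tame and $|F'|\le M$. Then $F$ is $s$-tame.

In particular, $s$-tameness does not depend on the representative, and it passes to bounded limits.

*Proof.* Assume $M\ge1$ and $|F|\le M$. Fix an ensemble of rate greater than $1/s$, and a small $\tau>0$ such that the rate exceeds $1/s+3\tau$. Choose $\delta>0$ with $4M\delta^\tau\le1$. Choose $F'$ so that $g=F-F'$ has $\|g_i\|_{U^s}\le\delta$ for all but $\tau m$ indices. Expand
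$$\mathsf T(F)=\sum_{J\subseteq I}\mathsf T_J,\qquad\mathsf T_J=\mathbb E\prod_{i\in J}g_i(c_i)\prod_{i\in I\setminus J}F'_i(c_i).$$

If $|J|\le3\tau m$, condition on $c|_J$. What remains is an ensemble of rate greater than $1/s$, so $|\mathsf T_J|\le(2M)^{3\tau m}e^{o(m)}$.

If $|J|>3\tau m$, choose a set $J'\subseteq J$ of $\lceil\tau m\rceil$ indices with $\|g_i\|_{U^s}\le\delta$. Split $I\setminus J'$ into sets $A_1,\dots,A_s$ of size at most $\lceil m/s\rceil$. Replace $c$ by $c+h^1+\dots+h^s$, with the $h^j$ independent and uniform in $C_{A_j}^D$. This does not change its distribution.

The factors indexed by $A_j$ ignore $h^j$. Also $h^j|_{J'}$ is uniform, because $|A_j|+|J'|\le n$. Applying Fact 2.1 for each fixed $c$ gives $|\mathsf T_J|\le(2M)^m\delta^{\tau m}\le2^{-m}$.

Summing over $J$, we get $|\mathsf T(F)|\le\exp\big(O_M(\tau\log(1/\tau))\,m+o(m)\big)$. Let $\tau\to0$. ∎

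### 4.2 Nonnegative Functions

**Proposition 4.4.** Fix $M$ and $D$. For every ensemble and every $F:\Omega_D\to[1/M,M]$,
$$\mathsf T(F)\le e^{o(m)}\prod_{i\in I}\mathbb EF_i.$$
Consequently, every bounded $F\ge0$ with $\mathbb E[F\mid i]\le1$ is tame.

*Proof.* The consequence follows by applying the bound to $F+\varepsilon$ and letting $\varepsilon\to0$.

For the bound, we induct on the bounded integer $\lceil|I|/\lfloor n/2\rfloor\rceil$, for all $M$ at once. If $|I|\le n$, the coordinates are independent and we are done. Otherwise write $I=A\sqcup B$ with $|A|=\lfloor n/2\rfloor$. Enlarging $M$, we may normalize so that $\mathbb EF_i=1$. Put
$$F_A(c)=\prod_{i\in A}F_i(c_i),\qquad\Phi(c)=\mathbb E_{h\in C_A^D}\prod_{i\in B}F_i(c_i+h_i).$$
Then $\mathsf T(F)=\mathbb E[F_A\Phi]$ and $\mathbb EF_A=1$. For a fixed integer $r\ge2$, Jensen's inequality gives
$$\mathsf T(F)^r\le\mathbb E[F_A\Phi^r]\le M^m\,\mathbb E_{h^1,\dots,h^r}\,\mathbb E_c\prod_{i\in B}\prod_{j=1}^rF_i(c_i+h_i^j).$$
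Apply the induction hypothesis on $B$ for each fixed $h^1,\dots,h^r$. We obtain
$$\mathsf T(F)^r\le M^me^{o(m)}\,\mathbb E_h\prod_{i\in B}\Psi_i(h_i^1,\dots,h_i^r),\qquad\Psi_i(t_1,\dots,t_r):=\mathbb E_x\prod_{j=1}^rF_i(x+t_j).$$
The $h^j$ form an ensemble on $B$ with parameter at least $n/2$. So it suffices to prove that $\Psi$ is tame, and then let $r\to\infty$.

The coefficient $\hat\Psi_i(\xi_1,\dots,\xi_r)$ equals $\prod_j\hat F_i(\xi_j)$ if $\sum_j\xi_j=0$, and is zero otherwise. Thus any one $\xi_j$ is determined by the others. The terms in which some $|\hat F_i(\xi_j)|<\delta$ therefore have total squared mass at most $r\delta^2M^{2r-2}$. At most $(M/\delta)^{2r}$ terms remain.

By Fact 2.2(2), $\Psi$ is a bounded limit of functions $\Psi'$ with boundedly many Fourier coefficients for each $i$. Each $\Psi'/\max(1,\mathbb E[|\Psi'|\mid i])$ is tame by Lemma 4.2. These functions also converge to $\Psi$, because $\Psi\ge0$ and $\mathbb E\Psi_i=1$. ∎

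### 4.3 Sums of Waves

For $d<D$, let $\mathcal B_d$ be the $\sigma$-algebra on $\Omega_D$ generated by the bounded sequences that ignore at least one of $v_0,\dots,v_d$. By Fact 2.2(2),
$$\mathbb E[g\mid\mathcal B_d]=0\iff\lim\mathbb E[g\,\phi_0\cdots\phi_d]=0\ \text{ whenever each $\phi_j$ ignores $v_j$ and }|\phi_j|\le1.\tag{4.1}$$

A *wave* is a function $\chi=\mathbf 1_E\,\psi(\xi v_0)$, where $\mathbf 1_E$ and $\xi:\Omega_D\to\mathbb F$ both ignore $v_0$. Products and conjugates of waves are waves. Let $\mathcal A_d$ be generated by $\mathcal B_d$ and all waves. Both $\mathcal B_d$ and $\mathcal A_d$ are translation-invariant.

The next proposition is the key estimate. It charges for the largest coefficient of a sum of waves, where the triangle inequality would charge for all of them.

**Proposition 4.5.** Let $\chi_1,\dots,\chi_K$ be waves with $\mathbb E[\chi_k\bar\chi_l\mid\mathcal B_d]=0$ for $k\ne l$. Let $b,b_1,\dots,b_K\in L^\infty(\mathcal B_d)$ satisfy $|b_k|\le b$ and $\mathbb E[b\mid i]\le1$. Then $F=\sum_kb_k\chi_k$ is tame.

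*Proof.* We induct on $d$, for all $D$ and $K$ at once.

**Base case.** Conditioning on $\mathcal B_0$ is averaging over $v_0$. So we can choose representatives of $b$ and the $b_k$ that ignore $v_0$ and satisfy $|b_k|\le b$. By orthogonality, after removing a null set from their supports, the waves have distinct frequencies wherever their supports overlap.

Fix $c^1,\dots,c^{D-1}$ and apply Lemma 4.2 to $c^0$. This gives $|\mathsf T(F)|\le e^{o(m)}\mathsf T(b)$, and $b$ is tame by Proposition 4.4.

**Discretization.** Let $d\ge1$. Consider a finite partition $A_1,\dots,A_N$ of $\Omega_D$ into sets that ignore $v_d$. Replace $b$ and the $b_k$ by their conditional expectations given $\mathcal B_{d-1}$ and this partition. The hypotheses are preserved, and the original $F$ is a bounded limit of the functions obtained in this way.

We may therefore assume that $b_k=b_k^\beta$ and $b=b^\beta$ on $A_\beta$, where $b_k^\beta,b^\beta\in L^\infty(\mathcal B_{d-1})$ and $|b_k^\beta|\le b^\beta$ everywhere. Explicitly,
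$$b_k^\beta=\mathbb E[b_k\mathbf 1_{A_\beta}\mid\mathcal B_{d-1}]\big/\mathbb E[\mathbf 1_{A_\beta}\mid\mathcal B_{d-1}],$$
with $0/0=0$, and likewise for $b^\beta$.

Write $\mathrm{Av}$ for averaging over $v_d$. For $\varepsilon\in(0,1)$, put
$$F^\beta=\sum_k\frac{b_k^\beta}{\varepsilon+\mathrm{Av}\,b^\beta}\,\chi_k,\qquad w=\varepsilon+\mathrm{Av}\,b.$$
Then $F=wF^\beta$ on $A_\beta$. By Fact 2.2(1), the coefficients of $F^\beta$ are $\mathcal B_{d-1}$-measurable.

**A high moment.** For a pattern $\boldsymbol\beta\in[N]^I$, let
$$\Phi_{\boldsymbol\beta}=\mathbb E_{c^d}\prod_{i\in I}F_i^{\beta_i}(c_i).$$
Let $\boldsymbol\beta(c)$ record which cell contains each $(i,c_i)$. Both $\boldsymbol\beta(c)$ and $\prod_iw_i(c_i)$ ignore $c^d$, so
$$\mathsf T(F)=\mathbb E\Big[\Phi_{\boldsymbol\beta(c)}\prod_{i\in I}w_i(c_i)\Big].$$
Let $M=1+\|b\|_\infty$, and let $r$ be even. Hölder's inequality gives
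$$|\mathsf T(F)|^r\le\mathsf T(w)^{r-1}\,(MN)^m\max_{\boldsymbol\beta}\mathbb E|\Phi_{\boldsymbol\beta}|^r.\tag{4.2}$$
By Proposition 4.4, $\mathsf T(w)\le(1+\varepsilon)^me^{o(m)}$.

Fix a maximizing pattern, extend it arbitrarily to $[m]$, and put $F^*_i=F_i^{\beta_i}$. Then $F^*=\sum_kb_k^*\chi_k$ with $|b_k^*|\le b^*$, where $b_k^*,b^*\in L^\infty(\mathcal B_{d-1})$ and $\mathrm{Av}\,b^*\le1$.

Replace $v_d$ by $r$ separate variables $v_d^{(1)},\dots,v_d^{(r)}$. Let $\tilde F$ be the product of the corresponding $r$ copies of $F^*$, half of them conjugated. Then $\mathbb E|\Phi_{\boldsymbol\beta}|^r=\mathsf T(\tilde F)$, for the ensemble with $r$ independent copies of $c^d$.

**Applying the induction hypothesis.** Expand $\tilde F$ as a sum over $(k_1,\dots,k_r)$ of waves with $\mathcal B_{d-1}$-measurable coefficients. These coefficients are dominated by the product of the $r$ copies of $b^*$. The mean of that product given $i$ is $\mathbb E[(\mathrm{Av}\,b^*)^r\mid i]\le1$.

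It remains to check orthogonality. Take two index tuples that differ in position $j$, and fix all copies of $v_d$ except $v_d^{(j)}$. The first wave times the conjugate of the second is then $\chi_{k_j}\bar\chi_{l_j}$, or its conjugate, times a function that ignores $v_d^{(j)}$ and is bounded by $1$. So criterion (4.1) for $\mathcal B_d$ implies criterion (4.1) for $\mathcal B_{d-1}$.

Hence $\tilde F$ is tame, and (4.2) gives $|\mathsf T(F)|\le(1+\varepsilon)^m(MN)^{m/r}e^{o(m)}$. Let $r\to\infty$ and $\varepsilon\to0$. ∎

With $d$ understood, call a wave $\chi$ *mean-free* if $\mathbb E[\chi\mid\mathcal B_d]=0$.

**Corollary 4.6.** Let $F\in L^\infty(\mathcal A_d)$ and $b\in L^\infty(\mathcal B_d)$, with $\mathbb E[b\mid i]\le1$. Suppose that $|\mathbb E[F\bar\chi\mid\mathcal B_d]|\le b$ for $\chi=1$ and for every mean-free wave $\chi$. Then $F$ is tame.

*Proof.* We first prove a zero-one law. Let $\chi=\psi(\xi v_0)$ be a wave of full support, and put $\phi=\mathbb E[\chi\mid\mathcal B_d]$. Translating $v_0$ by $t$ multiplies $\chi$ by the $\mathcal B_d$-measurable function $\psi(\xi t)$, so it does the same to $\phi$. By Fact 2.2(1), the function $a=\phi\bar\chi$ ignores $v_0$. Conditioning $\phi=a\chi$ on $\mathcal B_d$ gives $a=a^2$. Thus
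$$\mathbb E[\chi\mid\mathcal B_d]=\mathbf 1_E\,\chi\quad\text{for a set $E$ that ignores }v_0.\tag{4.3}$$

Suppose now that $F$ is an $L^\infty(\mathcal B_d)$-linear combination of waves $\eta_k=\psi(\xi_kv_0)$, where $0\le k\le K$ and $\eta_0=1$. Let $E_{kl}$ be the set that (4.3) assigns to $\eta_k\bar\eta_l$. Let $\chi_k$ be the restriction of $\eta_k$ to the complement of $\bigcup_{l<k}E_{kl}$.

The $\chi_k$ are orthogonal given $\mathcal B_d$, and $\chi_0=1$, so the others are mean-free. On $E_{kl}$, the wave $\eta_k$ is a $\mathcal B_d$-measurable multiple of $\eta_l$. By induction on $k$, the $\chi_k$ therefore span the same $L^\infty(\mathcal B_d)$-module as the $\eta_k$. Hence
$$F=\sum_k\mathbb E[F\bar\chi_k\mid\mathcal B_d]\,\chi_k,$$
and Proposition 4.5 applies.

A general $F$ is a bounded limit of such combinations $F'$, by Fact 2.2(2). The coefficients of $F'$ are dominated by $b'=b+\mathbb E[|F-F'|\mid\mathcal B_d]$. So the functions $F'/\max(1,\mathbb E[b'\mid i])$ are tame, and they converge boundedly to $F$. ∎

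### 4.4 The Layers of a Function

For $f$ on $\Omega_1$, define $\Sigma_df$ on $\Omega_{d+1}$ by
$$\Sigma_df(i,v_0,\dots,v_d)=f(i,v_0+\dots+v_d).$$
A sum of independent uniform elements of cosets of $C$ is uniform on a coset of $C$. So $f$ is $s$-tame if and only if $\Sigma_df$ is.

Let $\mathcal Z_d$ be the $\sigma$-algebra of sets $E\subseteq\Omega_1$ for which $\Sigma_d\mathbf 1_E$ is $\mathcal B_d$-measurable. Put $\Pi_d=\mathbb E[\,\cdot\mid\mathcal Z_d]$. In particular, $\Pi_0f=\mathbb E[f\mid i]$.

**Lemma 4.7.** We have $\mathcal Z_d\subseteq\mathcal Z_{d+1}$, and for $f\in L^\infty(\Omega_1)$,
$$\mathbb E[\Sigma_df\mid\mathcal B_d]=\Sigma_d\Pi_df,\qquad\mathbb E[\Sigma_df\mid\mathcal A_d]=\Sigma_d\Pi_{d+1}f.$$
Moreover, $\Pi_df=0$ if and only if $\|f\|_{U^{d+1}}=0$.

*Proof.* The range of $\Sigma_d$ is the range of $\mathrm{Av}_H$, where $H=\{t:\sum_jt_j=0\}$. By Fact 2.2(1), both conditional expectations preserve it. They therefore induce orthogonal projections on $L^2(\Omega_1)$. The first is $\Pi_d$; call the second $\Pi_d'$.

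If $\|f\|_{U^{d+1}}=0$, then $\Pi_df=0$ by Fact 2.1 and (4.1). Conversely, expand $\|f\|_{U^{d+1}}^{2^{d+1}}$ over two copies of each of $v_0,\dots,v_d$, and fix the second copies. This writes it as an average of correlations of $\Sigma_df$ of the kind in (4.1). So it vanishes if $\Pi_df=0$.

To prove $\Pi_d'=\Pi_{d+1}$, we show that they annihilate the same bounded functions. Suppose $\Pi_{d+1}f=0$. Take a test function $\psi(\xi v_0)\phi_0\cdots\phi_d$ for $\mathcal A_d$, and substitute $v_0+v_{d+1}$ for $v_0$. The result is a product of functions that each ignore one of $v_0,\dots,v_{d+1}$. So its correlation with $\Sigma_{d+1}f$ is zero, and $\Pi'_df=0$.

Suppose instead that $\Pi_{d+1}f\ne0$. Then $\|f\|_{U^{d+2}}>0$, and the formula for the $U^2$ norm gives
$$\lim\ \mathbb E_{i,v_1,\dots,v_d}\ \max_\xi\big|\mathbb E_{v_0}\,\Delta_{v_1}\cdots\Delta_{v_d}f_i(v_0)\,\psi(\xi v_0)\big|>0.$$
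The iterated derivative is $\Sigma_df$ times factors that each ignore one of $v_1,\dots,v_d$. Choose the maximizing $\xi$, and a phase that removes the absolute value, as functions of $(i,v_1,\dots,v_d)$. This exhibits a nonzero correlation of $\Sigma_df$ with an $\mathcal A_d$-measurable function, so $\Pi_d'f\ne0$.

Finally, $\mathcal B_d\subseteq\mathcal A_d$ gives $\mathcal Z_d\subseteq\mathcal Z_{d+1}$. ∎

The dual distance lets us pass from one layer to the next, even with a small exponential loss.

**Lemma 4.8.** Let $f\in L^\infty(\mathcal Z_d)$ be $s$-tame, let $g\in L^\infty(\Omega_1)$ satisfy $\Pi_dg=0$, and let $\lambda>0$. Suppose that $(1+\lambda)^{-1/s}(f+\zeta g)$ is $s$-tame for every $\zeta\in\mathbb C$ with $|\zeta|=1+\lambda$. Then $f+g$ is $s$-tame.

*Proof.* Let $M\ge1$ bound $f$ and $g$. By Lemma 4.7, there is a positive sequence $\delta\to0$ such that $\|g_i\|_{U^{d+1}}\le\delta$ for all but $o(m)$ indices. Put $N=\lceil\log(1/\delta)\rceil$.

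For each $m$, consider the partitions of $\Omega_{d+1}$ into at most $N$ cells that are common refinements of partitions $\pi_0,\dots,\pi_d$, where $\pi_j$ ignores $v_j$. Among the conditional expectations of $\Sigma_df$ on these partitions, let $F$ be the closest to $\Sigma_df$ in $L^2$. Since $N\to\infty$ and $\Sigma_df$ is $\mathcal B_d$-measurable, $F$ represents $\Sigma_df$.

Fix an ensemble of rate greater than $1/s$, and a small $\tau>0$ such that the rate exceeds $1/s+\tau$. Expand
$$\mathsf T(F+\zeta\Sigma_dg)=\sum_{J\subseteq I}\zeta^{|J|}\,\mathsf T_J,$$
where $J$ is the set of coordinates that use $g$. We treat three ranges.

- For $t\ge m/s$, the hypothesis and Cauchy's estimate give $\big|\sum_{|J|=t}\mathsf T_J\big|\le(1+\lambda)^{m/s-t}e^{o(m)}\le e^{o(m)}$.
- For $|J|\le\tau m$, conditioning on $c|_J$ gives $|\mathsf T_J|\le M^{\tau m}e^{o(m)}$, since $F$ is $s$-tame.
- For $\tau m<|J|<m/s$, each $c^j|_J$ is uniform. Split $\mathsf T_J$ according to the cells containing $(i,c_i)$ for $i\in I\setminus J$. Each of the at most $N^m$ indicators is a product of functions that each ignore some $c^j$. By Fact 2.1, $|\mathsf T_J|\le(NM^2)^m\delta^{\tau m/2}$, which is eventually less than $2^{-m}$.

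Sum these bounds at $\zeta=1$, and let $\tau\to0$. ∎

## 5 Proof of Main Results

### 5.1 Reed–Solomon Codes

We first isolate a condition on weights that gives the expected count.

**Proposition 5.1.** Fix $s\ge2$ and $M\ge1$. Let $w:\Omega_1\to[0,M]$ be a sequence with $\mathbb Ew_i=1$ for every $i$. Suppose there are $\gamma>0$ and sets $G_d\in\mathcal Z_d$, for $d<s$, such that
$$\mathbb E[w\mathbf 1_{G_d^c}\mid i]\le\frac1{4s},\qquad\big|\mathbb E[(\Sigma_dw)\bar\chi\mid\mathcal B_d]\big|\le\Sigma_d(\Pi_dw-\gamma\mathbf 1_{G_d})\tag{5.1}$$
for all mean-free waves $\chi$ on $\Omega_{d+1}$. Then $|\mathsf T(w)-1|\le e^{-\Omega(m)}$ for every ensemble of rate greater than $1/s$.

*Proof.* We may assume $\gamma\le1/(4s)$. Put
$$w_z=1-z+zw,\qquad\lambda=\gamma/M,\qquad y=\lambda/(20Ms).$$
For $x\in[0,1]$, the function $w_x$ satisfies (5.1) with $1/(2s)$ in place of $1/(4s)$. Indeed, its coefficients are at most
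$$\Sigma_d\big(\Pi_dw_x-(1-x)-x\gamma\mathbf 1_{G_d}\big).$$
So we keep $G_d$ if $x>1-1/(4s)$, and replace it by $\Omega_1$ otherwise.

Let $z\in\mathbb C$ satisfy $|z-x|\le y$, so that $|w_z-w_x|\le My$. We show by induction on $d<s$ that $\Pi_dw_z$ is $s$-tame. The base case is $\Pi_0w_z=1$.

For the step, put $f=\Pi_dw_z$ and $g=\Pi_{d+1}w_z-f$, and let $|\zeta|=1+\lambda$. By Lemma 4.7, $F=\Sigma_d(f+\zeta g)$ is $\mathcal A_d$-measurable and $\mathbb E[F\mid\mathcal B_d]=\Sigma_df$. The same lemma gives, for mean-free $\chi$,
$$\mathbb E[F\bar\chi\mid\mathcal B_d]=\zeta\,\mathbb E[(\Sigma_dw_z)\bar\chi\mid\mathcal B_d].$$
Since $\lambda\Pi_dw_x\le\gamma$, all these coefficients are dominated by $\Sigma_db$, where
$$b=(1+\lambda\mathbf 1_{G_d^c})\,\Pi_dw_x+2My.$$
Using $\log(1+\lambda)\ge0.6\lambda$ for $\lambda\le1$, we get
$$\mathbb E[b\mid i]\le1+\frac{\lambda}{2s}+\frac{\lambda}{10s}\le(1+\lambda)^{1/s}.$$
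By Corollary 4.6, $(1+\lambda)^{-1/s}F$ is tame. Lemma 4.8 then shows that $\Pi_{d+1}w_z$ is $s$-tame.

Next, $\|w_z-\Pi_{s-1}w_z\|_{U^s}=0$ by Lemma 4.7, so $w_z$ is $s$-tame by Lemma 4.3. Thus $|\mathsf T(w_z)|\le e^{o(m)}$ on the closure of
$$\mathcal U=\{z:\operatorname{dist}(z,[0,1])<y\}.$$
This bound is uniform in $z$, because a sequence of maximizers converges to some $z$ and gives a representative of $w_z$.

The polynomial $\mathsf T(w_z)-1$ is divisible by $z^{n+1}$, by $n$-wise independence. Let $\varphi$ map $\mathcal U$ conformally onto the unit disc, with $\varphi(0)=0$. The Schwarz lemma gives
$$|\mathsf T(w)-1|\le|\varphi(1)|^{n+1}e^{o(m)}=e^{-\Omega(m)}.\qquad∎$$

*Proof of Theorem 1.6.* If the theorem fails, there is a sequence of instances with $m\to\infty$ and relative error at least $e^{-o(m)}$. Normalize the weights to have mean one, so that $M^{-2}\le w\le M^2$. Fix an integer $s>1/R$.

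For mean-free $\chi$, subtracting the constant $M^{-2}$ from $w$ does not change $\mathbb E[(\Sigma_dw)\bar\chi\mid\mathcal B_d]$. Hence (5.1) holds with $\gamma=M^{-2}$ and $G_d=\Omega_1$. Proposition 5.1 gives a contradiction. ∎

*Proof of Theorem 1.4(1).* Let $w_i=1$ on $S_i$ and $w_i=1/M$ elsewhere. If every $Q$ misses more than $\varepsilon m$ lists, Theorem 1.6 gives $M^{-\varepsilon m}\ge\rho^m/2$ for large $m$. This fails once $M^\varepsilon>2/\rho$. ∎

*Proof of Theorem 1.4(2).* Suppose there is a sequence of counterexamples with $m\to\infty$, and fix an integer $s>1/R$. We construct weights that are supported on the lists and satisfy (5.1). Proposition 5.1 then gives $\mathsf T(w)>0$, so a perfect solution exists, which is a contradiction.

Put $\rho=\lim(1/p+\varepsilon)$. Choose a fixed integer $N\le p$ and a constant $\rho'$ with $1/N<\rho'<\rho$. If $p$ is constant along the ultrafilter, take $N=p$. Otherwise any large $N$ works.

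**The weights.** Let $S=\{(i,v):v\in S_i\}$, and put
$$G_d=\{\Pi_d\mathbf 1_S\ge\rho'\},\qquad G=\bigcap_{d<s}G_d.$$
Split $G^c$ according to the first $d$ for which $G_d$ fails. The $d$th piece lies in $\mathcal Z_d$, and $\Pi_d\mathbf 1_S<\rho'$ on it. Hence $\mathbb E[\mathbf 1_{S\setminus G}\mid i]\le\rho'$, and so $\mathbb E[\mathbf 1_{S\cap G}\mid i]\ge\rho-\rho'$.

Choose a representative of $G$ for which $\mathbb E[\mathbf 1_{S\cap G}\mid i]\ge(\rho-\rho')/2$ at every $i$. This is possible by adding $\{i\}\times\mathbb F$ to $G$ for the $o(m)$ exceptional indices. With $\eta=1/(4s)$, define
$$w=(1-\eta)\frac{\mathbf 1_{S\cap G}}{\mathbb E[\mathbf 1_{S\cap G}\mid i]}+\eta\,\frac{\mathbf 1_S}{\mathbb E[\mathbf 1_S\mid i]}.$$
Then $w$ is bounded, and each $w_i$ has mean one and is supported on $S_i$. The first condition in (5.1) holds because $G\subseteq G_d$.

**The coefficient bound.** Let $\chi$ be a mean-free wave on $\Omega_{d+1}$, and put
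$$h=\Sigma_d\mathbf 1_S,\qquad\sigma=\mathbb E[h\mid\mathcal B_d],\qquad\delta=\sigma-|\mathbb E[h\bar\chi\mid\mathcal B_d]|\ge0.$$
We claim that wherever $\sigma\ge\rho'$,
$$\delta\ge\delta_0:=\frac{(\sqrt{\rho'}-N^{-1/2})^2}{2N^2}.$$
Off the support of $\chi$ we have $\delta=\sigma$, so the claim is clear there.

For $0<j<N$, the substitution $v_0\mapsto jv_0$ is a bijection, because $N\le p$. It preserves criterion (4.1) and takes $\chi$ to $\chi^j$, so $\chi^j$ is mean-free.

Choose a unimodular $\mathcal B_d$-measurable $\omega$ with $\mathbb E[h\omega\chi\mid\mathcal B_d]=\sigma-\delta$, and let $\Gamma=\frac1N\sum_{j=0}^{N-1}(\omega\chi)^j$. On the support of $\chi$,
$$\mathbb E[|\Gamma|^2\mid\mathcal B_d]=\frac1N,\qquad|1-\Gamma|\le N|1-\omega\chi|,\qquad\mathbb E[h|1-\omega\chi|^2\mid\mathcal B_d]=2\delta.$$
The conditional $L^2$ triangle inequality, applied to $h=h\Gamma+h(1-\Gamma)$, gives
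$$\sqrt\sigma\le N^{-1/2}+N\sqrt{2\delta}.$$
This proves the claim. Since $w-\eta\mathbf 1_S\ge0$, the second condition in (5.1) holds with $\gamma=\eta\delta_0$. ∎

### 5.2 General MDS Codes

*Proof of Theorem 1.7.* Put $\ell_i(x)=(Bx)_i$ and $\alpha_i=1-(r_i-1)/p$. Suppose every $x$ violates at least $k\ge1$ constraints. It suffices to prove
$$\sum_i\alpha_i>n+k-1,\tag{5.2}$$
since this gives $m-k\ge n+\lfloor\sum_i(r_i-1)/p\rfloor$.

For a power $q'$ of $p$, let $\mathfrak a(q')$ be the monomial ideal $(x_1^{q'},\dots,x_n^{q'})^k$.

**A product in the ideal.** This step is the usual multiplicity form of the Combinatorial Nullstellensatz. The polynomial $\Phi=\prod_i\prod_{y\notin S_i}(\ell_i-y)$ vanishes to order at least $k$ at every point of $\mathbb F^n$. Write
$$\Phi=\sum_u\Phi_u\prod_\nu(x_\nu^q-x_\nu)^{u_\nu},$$
where each $\Phi_u$ has degree less than $q$ in every variable.

Take a nonzero $\Phi_u$ with $\sum_\nu u_\nu$ least, and a point of $\mathbb F^n$ at which it is nonzero. The $x_\nu^q-x_\nu$ are local coordinates at that point, so $\sum_\nu u_\nu\ge k$. The products $x^e\prod_\nu(x_\nu^q-x_\nu)^{u_\nu}$ with all $e_\nu<q$ have distinct top-degree monomials. Taking the top-degree part of $\Phi$ therefore gives
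$$\prod_i\ell_i^{\,q-|S_i|}\in\mathfrak a(q).$$
Note that $q-|S_i|<\alpha_iq$.

**A minimal product.** Consider all pairs $(q',b)$ of a power of $p$ and an integer vector such that $0\le b_i<\alpha_iq'$ and $G:=\prod_i\ell_i^{b_i}\in\mathfrak a(q')$. Choose one with $\sum_ib_i$ least, and write $\mathfrak a=\mathfrak a(q')$. Then $b\ne0$, so $q'>1$.

The set $O=\{i:p\nmid b_i\}$ is nonempty, since otherwise $(q'/p,b/p)$ would be a smaller pair. By minimality, $G_i:=G/\ell_i\notin\mathfrak a$ for $i\in O$. Since $\mathfrak a$ is generated by $p$th powers, it is closed under differentiation. Hence, for every $v\in\mathbb F^n$,
$$\partial_vG=\sum_{i\in O}b_i\,\ell_i(v)\,G_i\in\mathfrak a.\tag{5.3}$$

Fix $j\in O$. If $|O|\le n$, the MDS property gives a $v$ that isolates $G_j$ in (5.3), which is impossible. So $|O|>n$.

For each $J\subseteq O\setminus\{j\}$ of size $n-1$, the MDS property gives $v_J$ such that $\ell_i(v_J)=0$ exactly when $i\in J$. Put
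$$L_J=\prod_{i\in O\setminus(J\cup\{j\})}\ell_i.$$
Take $v=v_J$ in (5.3) and multiply by $L_J$. Every term with $i\ne j$ becomes a multiple of $G$, so $L_JG_j\in\mathfrak a$.

The $L_J$ are linearly independent, because $L_J(v_{J'})\ne0$ exactly when $J=J'$. There are $\binom{|O|-1}{n-1}$ of them, so they span all forms of degree $|O|-n$. Thus every monomial of that degree multiplies $G_j$ into $\mathfrak a$.

**Counting degrees.** Some monomial of $G_j$ lies outside $\mathfrak a$. Every monomial outside $\mathfrak a$ divides a monomial outside $\mathfrak a$ of degree $n(q'-1)+(k-1)q'$. Consequently,
$$\deg G_j+|O|-n>n(q'-1)+(k-1)q',$$
which gives $\sum_i(b_i+1)>(n+k-1)q'$. Each $\alpha_iq'$ is an integer, so $b_i+1\le\alpha_iq'$. This proves (5.2). ∎

*Proof of Proposition 1.9.* By the Gilbert–Varshamov bound, there is a linear code $\mathcal D\subseteq\mathbb F_p^m$ of distance greater than $n$ and dimension $\Omega(m)$. Let $B_0\in\mathbb F_p^{m\times N}$ generate $\mathcal D^\perp$. Any $n$ rows of $B_0$ are independent.

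Each $n\times n$ minor of $B_0A$ is thus a nonzero polynomial in the entries of an $N\times n$ matrix $A$. For a large power $q$ of $p$, some $A$ over $\mathbb F_q$ therefore makes $B=B_0A$ an MDS generator matrix.

Taking traces coordinatewise gives $\operatorname{Tr}(Bx)=B_0\operatorname{Tr}(Ax)\in\mathcal D^\perp$. Since $|\mathcal D^\perp|\le p^{m-\Omega(m)}$, a volume bound gives $z\in\mathbb F_p^m$ at distance at least $\delta m$ from $\mathcal D^\perp$, for some $\delta=\delta(p,R)>0$. Take $S_i=\{y:\operatorname{Tr}y=z_i\}$. ∎
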